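# The exponent 1/3 is the threshold for parabolic unique continuation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study parabolic equations whose leading coefficients are Lipschitz in space and $\alpha$-Hölder in time. For $\alpha<1/3$ and $n\ge2$ we construct nonzero solutions that stay supported in a fixed ball for all time. This answers a question of Koch and Tataru. For $\alpha=1/3$ we prove that time slices of solutions satisfy a Remez inequality with optimal dependence on the growth of the solution. We deduce null controllability from every space-time set of positive measure.

## 1. Results

Consider the real equation
$$\partial_tu-\operatorname{div}(A(x,t)\nabla u)=b(x,t)\cdot\nabla u+V(x,t)u,\tag{1}$$
where $A$ is symmetric and
$$\Lambda^{-1}I\le A\le\Lambda I,\qquad |A(x,t)-A(y,s)|\le\Lambda(|x-y|+|t-s|^\alpha),\qquad |b|+|V|\le\Lambda .\tag{$H_\alpha$}$$
For which $\alpha$ do the slices $u(\cdot,t)$ have the unique continuation property? When they do, how small can they be on a small set?

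### Previous results

Building on [2, 3, 4], Escauriaza, Fernández and Vessella [1] proved doubling and two-sphere one-cylinder inequalities under $(H_{1/2})$. Koch and Tataru [5] proved strong unique continuation under $(H_{1/3})$. Of this exponent they wrote: "It is not clear to the authors whether this condition is optimal or not." The counterexamples of Pliś [6] and Miller [7] do not decide the question. They either have coefficients that are not Lipschitz in space, or they concern backward uniqueness.

Propagation of smallness and observability from measurable sets are known for analytic coefficients [8, 9]. Burq and Moyano [11] treated time-independent Lipschitz coefficients, using the elliptic theory of Logunov and Malinnikova [10]. For coefficients Lipschitz in $(x,t)$, Burq and Zuily [12] proved qualitative uniqueness. Recently Zhu [13] (for $n=1$) and Wang and Zhang [14] (for all $n$) proved observability from measurable sets when $A=I$, $b=0$ and $V$ is bounded. The fixed-time estimate in [14] has constant $\exp(CN^{3/2})$, where $N$ is a logarithmic growth parameter like the one in Theorem 2.

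### New results

Put $\omega(h)=h^{1/3}\log^4(e^{12}+1/h)$. A bounded function with this modulus of continuity is $\alpha$-Hölder for every $\alpha<1/3$.

**Theorem 1 (failure below 1/3).** *Let $n\ge2$ and $\varepsilon_0>0$. There are a $2\pi$-periodic symmetric matrix $A_0(t)$ and real functions $u,V,\beta$ on $\mathbb R^n\times\mathbb R$ with the following properties.*

1. *$|A_0-I|\le\varepsilon_0$ and $|A_0(t)-A_0(s)|\le\varepsilon_0\,\omega(|t-s|)$.*
2. *The functions $u,V,\beta$ are $C^\infty$ in $x$ and $C^1$ in $t$, and they vanish for $|x|\ge1$. For every $t$, $u(\cdot,t)\not\equiv0$.*
3. *$V$ and $\beta$ are periodic in $t$ and have $C^1$ norm at most $\varepsilon_0$.*
4. *With $A=A_0+\beta\,e_1\otimes e_1$,*
$$\partial_tu=\operatorname{div}(A_0(t)\nabla u)+Vu,\qquad \partial_tu=A:D^2u,\qquad \partial_t(\partial_1u)=\operatorname{div}(A\nabla\partial_1u).$$

So even weak unique continuation fails for every $\alpha<1/3$. It fails with a leading part independent of $x$. It also fails without lower order terms, in both divergence and nondivergence form.

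**Theorem 2 (Remez inequality at 1/3).** *Let $n\ge1$ and $0<T\le1$. Let $u$ be a bounded solution of (1) in $B_2\times[-T,0]$ under $(H_{1/3})$. Suppose $g=u(\cdot,0)\not\equiv0$ on $B_1$, and put*
$$N=\frac1T+\log\frac{\sup|u|}{\sup_{B_1}|g|}.$$
*Then for every ball $B\subset B_1$ and every measurable $E\subset B$ with $|E|>0$,*
$$\sup_B|g|\le\Big(\frac{2|B|}{|E|}\Big)^{CN}\sup_E|g|,\qquad C=C(n,\Lambda).$$

Harmonic polynomials show that the linear dependence on $N$ is optimal. Taking $E$ to be a ball gives the doubling inequality. Taking $B=B_1$ gives
$$\sup_{B_1}|g|\le\big(\sup_E|g|\big)^\theta\big(e^{1/T}\sup|u|\big)^{1-\theta},\qquad \theta=\frac1{1+C\log(2|B_1|/|E|)} .$$
This is the two-sphere one-cylinder inequality of [1], with the small ball replaced by an arbitrary measurable set. To my knowledge it is new even for $A=I$.

**Theorem 3 (observability).** *Let $\Omega$ be a bounded connected $C^2$ domain, and assume $(H_{1/3})$ on $\Omega\times(0,T)$. For every measurable $\mathcal D\subset\Omega\times(0,T)$ of positive measure there is $C$ such that*
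$$\|u(T)\|_{L^2(\Omega)}\le C\iint_{\mathcal D}|u|$$
*for all solutions of (1) with zero Dirichlet data and $u(0)\in L^2(\Omega)$.*

By the usual duality, the Dirichlet problem for $\partial_ty-\operatorname{div}(A\nabla y)+\operatorname{div}(by)-Vy=1_{\mathcal D}f$ is null controllable with bounded controls.

Below $1/3$ this fails even for open control sets. Take $\Omega\supset\overline B_1$, $b=V=0$, and the matrix $A(x,-t)$ from Theorem 1. Then $\int y(x,t)\,\partial_1u(x,-t)\,dx$ is conserved, whatever control acts outside $B_1$. So neither null nor approximate controllability holds.

### Method

Here is the origin of the exponent. A wave packet of complex frequency $\kappa$ and width $\kappa^{-1/2}$ moves with speed about $\kappa$, so it stays in place for a time $h=\kappa^{-3/2}$. In that time, an oscillation of $A$ of size $h^\alpha$ changes its logarithmic amplitude by $\kappa^2h^{1+\alpha}=\kappa^{(1-3\alpha)/2}$. If $\alpha<1/3$, the packet can grow from negligible size and decay again before it moves.

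Cutting off exponential solutions where they are negligible is an idea of Pliś, Cohen and Hörmander [6, 17]. We add a correction step that moves the remaining error away from the zeros of the solution.

The positive results use the Gaussian frequency of [4, 1], a frequency-dependent regularization in time in the spirit of [18], and a subdivision of cubes modelled on [10]. Star-shapedness at the boundary is used as in [16], and the final iteration in time follows [15, 8].

We use standard parabolic theory [19], in the interior and at $C^2$ boundaries with zero data: $W^{2,1}_p$ regularity, the maximum principle, energy estimates, $L^2$–$L^\infty$ bounds and gradient bounds. The notation of Section 2 is independent of the later sections.

## 2. Proof of Theorem 1

### 2.1. The coefficients

The function $\omega$ is increasing, and $\omega(rh)\le r^{1/3}\omega(h)$ for $r\ge1$. Let $(M_k)_{k\ge1}$ be a periodic sequence that runs through a basis of the traceless symmetric matrices, with each element occurring twice in a row. Set
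$$W(t)=\sum_{k\ge1}k^42^{-k/3}\sin(2^kt)M_k,\qquad D(t,s)=\int_t^{t+s}W-\int_{t-s}^tW .$$
Splitting the series at $2^k\approx|t-t'|^{-1}$ gives $|W(t)-W(t')|\le C\omega(|t-t'|)$. Hence $|D(t,s)|\le C|s|\,\omega(|s|)$.

**Lemma 4.** *There is $c_1=c_1(n)>0$ with the following property. For every $t$, every $0<h\le1$ and every unit vector $\nu$, there are $s\in(0,h]$ and a unit vector $\theta_0$ such that $D=D(t,s)$ satisfies*
$$D\theta_0\cdot\theta_0\ge c_1h\omega(h),\qquad D\theta_0\cdot\theta_0-D\nu\cdot\nu\ge c_1h\omega(h).$$

*Proof.* We have
$$D(t,s)=2\sum_kk^42^{-4k/3}\cos(2^kt)\,(1-\cos(2^ks))\,M_k.$$
Choose an even Schwartz function $\eta$ such that $\int\eta(s)\cos(rs)\,ds$ equals $1$ for $r=1$ and vanishes for $r\in[0,\frac12]\cup[2,\infty)$. Then
$$\int D(t,2^{-k}s)\eta(s)\,ds=-2k^42^{-4k/3}\cos(2^kt)M_k.\tag{2}$$
For $R\ge2$, the region $|s|>R$ contributes at most $Ck^42^{-4k/3}\int_{|s|>R}|s|^{4/3}|\eta|$.

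Fix a unit vector $\nu'\perp\nu$. The matrix $\nu\otimes\nu'+\nu'\otimes\nu$ is traceless, so some basis element $M$ has $|M\nu\cdot\nu'|\ge c$. Also $\max(|\cos x|,|\cos2x|)\ge\frac12$ for all $x$. Hence there is $k$ with
$$ch/R\le2^{-k}\le h/R,\qquad |\cos(2^kt)M_k\nu\cdot\nu'|\ge c.$$
Take $R=R(n)$ large. Then (2) yields $s\in(0,h]$ with $|D\nu\cdot\nu'|\ge ch\omega(h)$.

Let $\mu$ be the largest eigenvalue of $D$, with unit eigenvector $\theta_0$. Since $D$ is traceless, $\mu\ge|D|/n$. This gives the first inequality. Cauchy–Schwarz for the nonnegative form $\mu I-D$ gives $|D\nu\cdot\nu'|^2\le2|D|(\mu-D\nu\cdot\nu)$. Since $|D|\le Ch\omega(h)$, the second inequality follows. ∎

Let $A_0=I+\varepsilon W$, with $\varepsilon>0$ fixed and small in terms of $n$ and $\varepsilon_0$. In particular $\frac12I\le A_0\le2I$.

Let $\lambda$ be a large parameter. Constants below may depend on $n$ and $\varepsilon$, but not on $\lambda$ or on the point considered. The symbol $o(1)$ refers to $\lambda\to\infty$, uniformly. We work on $B_1\times\mathbb T$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$, with the operator
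$$L=\partial_t-A_0(t):D^2-\lambda^2 .$$

### 2.2. Wave packets

On $B_1$ put
$$d=1-|x|^2,\qquad\phi=-\lambda e^{1/d},\qquad\kappa=\lambda d^{-2}e^{1/d},\qquad\ell=\log\kappa .$$
Then $\kappa\ge\lambda$ and $\ell\ge1/d$. Direct computation gives $\nabla\phi=-2\kappa x$ and
$$|\nabla\phi|^2+\lambda^2\approx\kappa^2,\qquad|D^2\phi|\le C\kappa\ell^2,\qquad|\partial^\gamma\kappa|\le C_\gamma\kappa\ell^{2|\gamma|},\qquad\phi\le-\kappa/\ell^2.\tag{3}$$
Fix $z_0=(x_0,t_0)$, and write $\kappa_0=\kappa(x_0)$, $\ell_0=\ell(x_0)$. The ball $|x-x_0|\le\kappa_0^{-1/4}$ lies in $B_1$. On it, $\kappa=(1+o(1))\kappa_0$ and $\ell^2=\ell_0^2+o(1)$. Define
$$\rho=(\kappa_0\ell_0)^{-1/2},\qquad h=\rho^3,\qquad\sigma=\rho^2/\ell_0^2,\qquad Q_r(z_0)=\{|x-x_0|\le r\rho,\ |t-t_0|\le rh\}.$$
These scales satisfy
$$\kappa_0h=\sqrt\sigma,\qquad h=o(\sigma),\qquad\kappa_0\ell_0^2=o(1/\sigma),\qquad\kappa_0^2\,h\,\omega(h)\approx\ell_0^2.\tag{4}$$

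We write $F\prec m$ if, for all $\gamma$ and $i\in\{0,1\}$, the derivative $\partial_x^\gamma\partial_t^iF$ is continuous and
$$|\partial_x^\gamma\partial_t^iF|\le C_\gamma\kappa^{|\gamma|+2i}m.$$

**Lemma 5.** *There are constants $a,r,c_2\in(0,1)$ and $R>1$ such that, for large $\lambda$, every $z_0$ has a unit vector $\theta_0$ with the following property. Let $\theta$ be a unit vector within distance $c_2$ of $\theta_0$ or $-\theta_0$. Then there are a complex solution of $LG=0$ on $Z=\{|x-x_0|\le R\rho,\ |t-t_0|\le h\}$ and a smooth cutoff $0\le\psi\le1$, supported in $\{|x-x_0|\le R\rho/2,\ |t-t_0|<h\}$, such that:*

*(a) $\psi=1$ and $|G|\ge e^{\phi-a\ell^2}$ on $Q_r(z_0)$, while $|G|\le e^{\phi+C\ell^2}$ on $Z$.*

*(b) $|G|\le e^{\phi-4a\ell^2}$ on the closure of $\{0<\psi<1\}$.*

*(c) On $Z$ we have $\psi\prec1$, $G\prec|G|$, $\nabla\log G=\zeta+o(\kappa)$ and $D^2\log G=o(\kappa^2)$. Here $\zeta\in\mathbb C^n$ is constant, $|\zeta|\approx|\operatorname{Im}\zeta|\approx\kappa_0$, and $\operatorname{Im}\zeta$ is a positive multiple of $\theta$.*

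*Proof.* Let $p=\nabla\phi(x_0)=|p|\nu$ with $|\nu|=1$. Take $s,\theta_0,D$ from Lemma 4, applied to $t_0,h,\nu$. Let $\bar A$ be the mean of $A_0$ over $[t_0-s,t_0+s]$. Let $\xi$ be the positive multiple of $\theta$ with
$$\bar A\xi\cdot\xi=\bar Ap\cdot p+\lambda^2.\tag{5}$$
Then $|\xi|^2=(1+O(\varepsilon))(|p|^2+\lambda^2)$. If $\varepsilon$ and $c_2$ are small in terms of $n$, Lemma 4 and $|D|\le Ch\omega(h)$ give
$$D\xi\cdot\xi-Dp\cdot p\ge\tfrac12c_1(|p|^2+\lambda^2)\,h\omega(h).$$
Set
$$P(t)=\int_{t_0}^tA_0,\qquad \Gamma(t)=Pp\cdot p-P\xi\cdot\xi+\lambda^2(t-t_0).$$
By (5), $\Gamma(t_0+s)=\Gamma(t_0-s)$ and $\Gamma'=(A_0-\bar A):(p\otimes p-\xi\otimes\xi)$. Also $P(t_0+s)+P(t_0-s)=\varepsilon D$. So by (4) there is a constant $a\in(0,1)$ such that
$$\Gamma(t_0)=0,\qquad\Gamma(t_0\pm s)\le-6a\ell_0^2,\qquad|\Gamma'|\le C\ell_0^2/h\quad\text{for }|t-t_0|\le h.\tag{6}$$

Put $y=x-x_0$ and $\zeta=p+i\xi$. With the bilinear dot product, define
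$$G=\det(I+P/\sigma)^{-1/2}\exp\Big(\phi(x_0)+\zeta\cdot y+P\zeta\cdot\zeta+\lambda^2(t-t_0)-\tfrac14(\sigma I+P)^{-1}(y+2P\zeta)\cdot(y+2P\zeta)\Big).$$
If $K$ solves $\partial_tK=A_0:D^2K$, then so does $e^{\zeta\cdot y+P\zeta\cdot\zeta}K(y+2P\zeta,t)$. Taking for $K$ the Gaussian with covariance $2(\sigma I+P)$ shows that $LG=0$.

For $|t-t_0|\le h$, (4) gives $|P|=o(\sigma)$ and $|P\zeta|\le C\sqrt\sigma$. For $|y|\le\kappa_0^{-1/4}$, (3) and (4) give $\phi(x)=\phi(x_0)+p\cdot y+o(1)|y|^2/\sigma$. In this region, therefore,
$$\Gamma(t)-\frac{|y|^2}{\sigma}-C\le\log|G|-\phi\le\Gamma(t)-\frac{|y|^2}{8\sigma}+C.\tag{7}$$

Choose $r$ so small that $r^2\le a/4$ and that $\Gamma$ varies by at most $a\ell_0^2/4$ on intervals of length $2rh$. By (6), $s>2rh$. Choose $R$ so large that the right side of (7) is at most $-5a\ell_0^2$ for $|y|\ge R\rho/4$.

Let $\psi$ be a product of standard cutoffs, equal to $1$ on $\{|y|\le R\rho/4,\ |t-t_0|\le s-rh\}$ and supported in $\{|y|\le R\rho/2,\ |t-t_0|<s\}$. Then (6) and (7) give (a) and (b).

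Finally, $\log G$ is quadratic in $y$. On $Z$ its gradient is $\zeta+O(\rho/\sigma)=\zeta+o(\kappa)$, and its Hessian is $O(1/\sigma)=o(\kappa^2)$. The equation controls time derivatives. Since $\rho^{-1}\le\kappa$ and $h^{-1}\le\kappa^2$, (c) follows. ∎

### 2.3. An approximate solution

Choose a maximal family of points $z_j\in B_1\times\mathbb T$ for which the boxes $Q_{r/4}(z_j)$ are disjoint. Boxes that meet have the same $\rho$ and $h$ up to factors $1+o(1)$. Hence the boxes $Q_r(z_j)$ cover $B_1\times\mathbb T$. By comparing volumes, each $Q_R(z_j)$ meets at most $J$ others, with $J$ independent of $\lambda$.

Choose directions $\theta_j$ allowed by Lemma 5, one after another, so that
$$\theta_j\cdot e_1\ge c_3,\qquad|\theta_j-\theta_k|\ge c_3\quad\text{whenever }k\ne j\text{ and }Q_R(z_j)\cap Q_R(z_k)\ne\emptyset.\tag{8}$$
This is possible for a small constant $c_3$, because $n\ge2$. Indeed, the allowed set is symmetric, so it has a fixed positive measure in the hemisphere $\theta\cdot e_1>0$. Conditions (8) remove from it only a thin band and at most $J$ small caps.

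With the corresponding $G_j,\psi_j,\zeta_j$, put
$$w=\operatorname{Re}\sum_j\psi_jG_j,\qquad m=\Big(\sum_j|\psi_jG_j|^2\Big)^{1/2},\qquad f=Lw.$$
By (a) and (b), $|G_j|\le m$ on $\operatorname{supp}\psi_j$. Lemma 5 therefore gives
$$e^{\phi-a\ell^2}\le m\le e^{\phi+C\ell^2},\qquad w\prec m,\qquad m^{-1}\prec m^{-1},\qquad|\partial_x^\gamma f|\le C_\gamma\kappa^{|\gamma|+2}e^{\phi-4a\ell^2}.\tag{9}$$
The derivatives $\partial_x^\gamma f$ are continuous.

**Lemma 6.** *For each $\delta\in(0,1)$ there is $\eta>0$ such that the following holds for large $\lambda$ and every $(x_*,t)$. The inequalities*
$$|w|\ge2\eta m,\qquad|\partial_1^2w|\ge2\eta\kappa^2m$$
*both hold at time $t$ on at least half, in measure, of the ball $B(x_*,\delta/\kappa(x_*))$.*

*Proof.* Let $\kappa_*=\kappa(x_*)$ and $B_*=B(x_*,1/\kappa_*)$. Suppose $\psi_j(\cdot,t)$ is neither identically $0$ nor identically $1$ on $B_*$. Then (b) and (c) show that $|G_j|=o(m(x_*,t))$ on $B_*$. Applying (c) to the remaining indices, we obtain
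$$\frac{w(x_*+y/\kappa_*,t)}{m(x_*,t)}=F(y)+o(1)\quad\text{in }C^2(B_1),\qquad F(y)=\operatorname{Re}\sum_jb_je^{k_j\cdot y}.$$
The sum has at most $J+1$ terms, $\frac12\le\sum|b_j|^2\le1$, and $k_j=\zeta_j/\kappa_*$. By (8),
$$|k_j|\le C,\qquad \operatorname{Im}k_j\cdot e_1\ge c,\qquad |k_i-k_j|\ge c\quad(i\ne j).$$

These conditions define a compact set of parameters, independent of $\lambda$. For each choice of parameters, the exponents $k_j,\bar k_j$ are distinct and have nonzero first components. So $F$ and $\partial_1^2F$ are nonzero analytic functions, and their zero sets have measure zero. By compactness there is a uniform $\eta'>0$ such that $\min(|F|,|\partial_1^2F|)\ge\eta'$ on half of $B_\delta$. By (9), $m\approx m(x_*,t)$ on $B_*$. The lemma follows. ∎

### 2.4. The correction

Let $0\le\chi_0\le1$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $(-2,2)$. Set
$$\chi=\chi_0\Big(\frac w{\eta m}\Big)\,\chi_0\Big(\frac{\partial_1^2w}{\eta\kappa^2m}\Big).$$
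Then $\chi\prec1$ by (9).

Cover $B_1$ by balls $B(x_*,\delta/\kappa(x_*))$ with overlap at most $C_n$. At each time, $\chi=1$ on half of each ball. Poincaré's inequality on these balls gives, for compactly supported $z\in H^1(B_1)$,
$$\int\kappa^2z^2\le C_n\delta^2\int|\nabla z|^2+C_n\int\kappa^2\chi z^2 .$$
Fix $\delta$ small and $K_0$ large, depending only on $n$, and put $q=K_0\kappa^2\chi$. Then
$$20\int\kappa^2z^2\le\int\big(\tfrac12|\nabla z|^2+qz^2\big).\tag{10}$$

We now solve
$$Lv+qv=-f\quad\text{on }B_1\times\mathbb T.\tag{11}$$
Let $\Phi=\phi-3a\ell^2$. For large $\lambda$ we have $|\nabla\Phi|\le3\kappa$, and so $A_0\nabla\Phi\cdot\nabla\Phi+\lambda^2\le19\kappa^2$.

First consider (11) on $B_\varrho$, $\varrho<1$, with zero Dirichlet data. For $z=e^{-\Phi}v$, testing with $e^{-\Phi}z$ gives
$$\frac12\frac d{dt}\int z^2+\int\Big(A_0\nabla z\cdot\nabla z+(q-A_0\nabla\Phi\cdot\nabla\Phi-\lambda^2)z^2\Big)=-\int e^{-\Phi}fz .$$
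By (10), the second integral is at least $\int\kappa^2z^2$. Hence the period map is a strict contraction in $L^2(B_\varrho,e^{-2\Phi}dx)$, and there is a periodic solution. Integrating over a period and using (9), we find
$$\iint\kappa^2e^{-2\Phi}v^2\le\iint\kappa^{-2}e^{-2\Phi}f^2\le C\iint\kappa^2e^{-2a\ell^2}\le C .$$

Rescale an interior cylinder of radius $\kappa^{-1}$ and height $\kappa^{-2}$ to unit size. Equation (11) stays uniformly parabolic, and all $x$-derivatives of its coefficients are uniformly bounded. The root mean square of $v$ on the cylinder is at most $C\kappa^{n/2}e^\Phi$. Differentiating in $x$ and applying the local energy inequality bounds all $x$-derivatives of $v$. The equation then bounds their time derivatives.

Letting $\varrho\to1$ along a subsequence, we obtain a real solution of (11) with $v\prec\kappa^{n/2}e^\Phi$. By (9),
$$v\prec e^{-a\ell^2}m.\tag{12}$$

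Let $U=w+v$, so that $LU=-qv$. For large $\lambda$, (12) gives
$$|U|\ge\tfrac12\eta m,\qquad|\partial_1^2U|\ge\tfrac12\eta\kappa^2m\qquad\text{on }\operatorname{supp}\chi .$$
In particular $U(\cdot,t)\not\equiv0$ for every $t$. Define
$$V=-qv/U,\qquad\beta=-qv/\partial_1^2U,$$
with both equal to zero off $\operatorname{supp}\chi$. Then
$$LU=VU=\beta\,\partial_1^2U,\qquad V\prec\kappa^2e^{-a\ell^2},\qquad\beta\prec e^{-a\ell^2},\qquad U\prec e^{\phi+C\ell^2}.$$

Since $\ell=\log\kappa$ and $\phi\le-\kappa/\ell^2$, these three bounds decay faster than every power of $\kappa$. As $\kappa\to\infty$ at $\partial B_1$, the functions $U,V,\beta$ extend by zero with the stated regularity. As $\kappa\ge\lambda$, the $C^1$ norms of $V$ and $\beta$ are at most $\varepsilon_0$ for large $\lambda$.

The function $u=e^{-\lambda^2t}U$ solves the first two equations of Theorem 1. Differentiating the second in $x_1$ gives the third. ∎

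## 3. A growth estimate at the exponent 1/3

In Sections 3 and 4 we reverse time. Thus
$$\partial_tu+\operatorname{div}(A\nabla u)+b\cdot\nabla u+Vu=0\quad(t\ge0),\qquad g=u(\cdot,0).\tag{13}$$
The next estimate uses $u$ only on a cylinder of height $1/N$. This allows us to iterate it without loss.

**Proposition 7.** *There are $\delta,c,C>0$, depending only on $n$, with the following property. Let $N\ge1$. Let $D=\mathbb R^n$, or $D=\{x_n>\gamma(x_1,\dots,x_{n-1})-\frac12\}$ with $\|\gamma\|_{C^2}\le\delta$. Let $u$ solve (13) in $(D\cap B_8)\times[0,1/N]$ and vanish on $\partial D$, and extend it by zero. Assume*
$$|A-I|+|b|+|V|\le\delta,\qquad|A(x,t)-A(y,t')|\le\delta(|x-y|+|t-t'|^{1/3}),\qquad\sup|u|\le e^N\sup_{B_1}|g|.$$
*Then for $|x|\le1$, $0\le t\le c/N$ and $0<r\le1$,*
$$|u(x,t)|\le CN^n\exp\Big(CN\,\frac{|x|^2+Nt}{r^2}\Big)\sup_{B_r}|g|.$$

*Proof.* Normalize $\sup_{B_1}|g|=1$. A linear change of variables within $C\delta$ of the identity makes $A(0,0)=I$. The coefficient bounds then hold on $B_7$ with $C\delta$ in place of $\delta$, and $|g(x_*)|=1$ for some $|x_*|\le\frac32$. It suffices to prove the estimate for $|x|\le2$ in the new variables.

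Put $T_0=c_0/N$. We will choose $c_0$ small, and then $\delta$ small. Until then, constants depend on neither. Norms and inner products are those of $L^2(D)$.

**Step 1: localization.** Fix $t\le T_0$ and $\tau\ge1$. The function
$$(x,t')\mapsto e^{t-t'}\sup_{B_{5/2}}|u(\cdot,t)|+2e^{N-\tau/\sqrt n+C\tau^2(t-t')}\sum_j\cosh\big(\tau(x-x_*)_j\big)$$
is a supersolution of (13). By the maximum principle it dominates $|u|$ on $(D\cap B_1(x_*))\times[0,t]$. Take $\tau$ to be a large multiple of $N$, and $c_0$ small. Evaluating at $(x_*,0)$ gives $\sup_{B_{5/2}}|u(\cdot,t)|\ge\frac14$. Since $|\nabla u|\le e^{CN}$ on $B_6\times[0,T_0]$, it follows that
$$\int_{B_3}u(\cdot,t)^2\ge e^{-CN}.$$

Let $F=\chi u$, where $\chi\in C_c^\infty(B_6)$ equals $1$ on $B_5$. Then $F$ solves (13) with a right side $R_0$ that is supported in $5\le|x|\le6$ and bounded by $e^{CN}$.

Fix $0<a\le T_0/8$ and write $s=t+a$. For $s\le T_0$ put
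$$\varphi=-\frac{|x|^2}{8s},\qquad w=e^\varphi F,\qquad H=\|w\|^2 .$$
Since $1/s\ge N/c_0$, for small $c_0$ we have
$$e^{-3/s}\le H\le e^{1/s},\qquad\|e^\varphi R_0\|^2\le H.\tag{14}$$

**Step 2: regularization in time.** Set
$$h=(s/N)^{3/4},\qquad\tilde A(x,t)=\frac1h\int_t^{t+h}A(x,t')\,dt'.$$
Note that $t+h\le1/N$. Set also
$$\epsilon=\delta(Ns)^{1/4}\le\delta,\qquad\mu=\frac{|x|^2}{s^2}+\frac Ns,\qquad m=\frac{\epsilon s\mu}N=\epsilon\Big(1+\frac{|x|^2}{Ns}\Big).$$
The Hölder condition gives $|\tilde A-A|\le C\delta h^{1/3}$ and $|\partial_t\tilde A|\le C\delta(h^{-2/3}+h^{1/3}/s)$. Moreover $\delta|x|\le m$ and $\delta t^{1/3}\le\epsilon$. Therefore
$$|\tilde A-A|\le C\epsilon N^{-1/2},\qquad|\tilde A-I|+|x||\nabla\tilde A|+s|\partial_t\tilde A|\le Cm.\tag{15}$$
We also still have $|\tilde A-I|+|\nabla\tilde A|\le C\delta$.

Define
$$X=\tilde Ax,\qquad W=\frac{2|x|^2-X\cdot x}{16s^2},\qquad S=-\operatorname{div}(\tilde A\nabla\,\cdot\,)+W,\qquad K=X\cdot\nabla+\tfrac12\operatorname{div}X .$$
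The operator $S$ is symmetric and $K$ is antisymmetric. A direct computation gives
$$\partial_tw=Sw-\frac{Kw}{2s}+f,\qquad f=e^\varphi\big[\operatorname{div}((\tilde A-A)\nabla F)-b\cdot\nabla F-VF+R_0\big].$$
Put
$$J=\langle Sw,w\rangle,\qquad\mathcal N=\frac{sJ}H,\qquad P=|\nabla w|^2+\frac{|x|^2}{s^2}w^2 .$$
Then $J\approx\int P$. Both $H$ and $J$ are absolutely continuous, because $w\in H^1_tL^2_x\cap L^2_t(H^2\cap H^1_0)$ and $\tilde A$ is Lipschitz.

We have $H'=2J+2\langle f,w\rangle$. Integrate the divergence term in $\langle f,w\rangle$ by parts and use (14). For small $\delta$ this gives
$$J-CH\le H'\le3J+CH.\tag{16}$$

**Step 3: an elliptic estimate.** Let $z=Sw-(J/H)w$, which is orthogonal to $w$. Let
$$Y^2=\|Sw\|^2+\frac{N^2}{s^2}H=\|z\|^2+\frac{\mathcal N^2+N^2}{s^2}H .$$
Note that $J\le sY^2/N$. Testing $Sw$ against $\mu w$, and using $|\nabla\mu||w||\nabla w|\le P/s$, gives
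$$\int\mu P\le CY\|\mu w\|+CY^2.$$
Also $\|\mu w\|^2\le2\int\mu P+2Y^2$. So both quantities are at most $CY^2$. Since $|W|\le C\mu$, the elliptic $H^2$ estimate now yields
$$\int\mu P+\|\mu w\|^2+\|D^2w\|^2\le CY^2.\tag{17}$$
In particular $\|e^\varphi D^2F\|\le CY$. We also have $\|e^\varphi\nabla F\|^2+H\le CsY^2/N$. With (14), (15) and $\delta^2s\le\epsilon$, this gives
$$\|f\|^2\le C\epsilon Y^2/N+2H.\tag{18}$$

**Step 4: almost monotonicity.** By (15),
$$\nabla X=I+O(m),\qquad X\cdot\nabla W=2W+O(m|x|^2/s^2),\qquad s\,\partial_tW=-2W+O(m|x|^2/s^2).$$
Let $\nu$ be the outer normal of $D$. Rellich's identity and integration by parts give
$$\begin{aligned}
\langle-\operatorname{div}(\tilde A\nabla w),X\cdot\nabla w\rangle&=\Big(1-\frac n2\Big)\int\tilde A\nabla w\cdot\nabla w-\frac12\int_{\partial D}(X\cdot\nu)\,\tilde A\nabla w\cdot\nabla w+O\Big(\int mP\Big),\\
\langle Ww,X\cdot\nabla w\rangle&=-\Big(1+\frac n2\Big)\int Ww^2+O\Big(\int mP\Big).
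\end{aligned}$$
The remaining part of $\langle Sw,Kw\rangle$ needs no integration by parts:
$$\tfrac12\langle Sw,(\operatorname{div}X)w\rangle=\tfrac n2J+O(\|Sw\|\,\|mw\|).$$
By (17), all the errors are $O(\epsilon sY^2/N)$. On $\partial D\cap B_6$ we have $X\cdot\nu=\frac12+O(\delta)>0$. Adding the three identities,
$$\langle Sw,Kw\rangle\le\int(\tilde A\nabla w\cdot\nabla w-Ww^2)+C\epsilon sY^2/N .$$
Next,
$$sJ'=2s\langle Sw,Sw+f\rangle-\langle Sw,Kw\rangle-2\int Ww^2+O\Big(\int mP\Big).$$
Hence $(sJ)'\ge2s\langle Sw,Sw+f\rangle-C\epsilon sY^2/N$. Since $H'=2\langle w,Sw+f\rangle$,
$$H\mathcal N'\ge2s\langle z,Sw+f\rangle-\frac{C\epsilon s}NY^2\ge s\|z\|^2-s\|f\|^2-\frac{C\epsilon s}NY^2 .$$
Insert (18). For small $\delta$, the term $s\|z\|^2$ absorbs the contribution of $\|z\|^2$ to $Y^2$. We obtain
$$\mathcal N'\ge-\frac{C\epsilon}{Ns}(\mathcal N+N)^2-2s,\qquad\text{and so}\qquad\Big(\frac N{N+\mathcal N}\Big)'\le\frac{C\epsilon}s+2s.\tag{19}$$

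By (14) and (16), $\int_{T_0/2}^{T_0}\mathcal N\,ds/s\le C/T_0$. So $\mathcal N\le CN/c_0$ at some $s_1\in[T_0/2,T_0]$. Integrating (19) from $s$ to $s_1$ gives
$$\frac N{N+\mathcal N}\ge\frac{c_0}C-C\delta-c_0^2\qquad(a\le s\le T_0/2).$$
Now fix $c_0$ small, and then $\delta$ small. We conclude that
$$\mathcal N\le CN\qquad(a\le s\le T_0/2),\tag{20}$$
uniformly in $a$.

**Step 5: conclusion.** Take $a=c_1r^2/N$ with $c_1$ small. At $t=0$, (20) gives
$$\int|x|^2w^2\le Ca^2J\le CaNH\le\tfrac12r^2H.$$
By Chebyshev's inequality,
$$H(0)\le2\int_{B_r}w^2\le Ca^{n/2}\sup_{B_r}g^2 .$$
By (16) and (20), $H(t)\le e^{CNt/a}H(0)$ when $t+a\le T_0/2$.

For $|x|\le2$ and $t\le T_0/4$, apply the local $L^2$–$L^\infty$ bound on $B_{\sqrt{a/N}}(x)\times[t,t+a/N]$. It gives
$$u(x,t)^2\le C\Big(\frac Na\Big)^{n/2}e^{|x|^2/2a}\sup_{[t,\,t+a/N]}H\le CN^{n/2}\exp\Big(\frac{|x|^2+CNt}a\Big)\sup_{B_r}g^2 .$$
This is the required estimate. ∎

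## 4. Proof of Theorem 2

Let $u$ solve (13) under $(H_{1/3})$. Constants now depend on $n$ and $\Lambda$. Put $R=20\Lambda$, and let $r_0\le1$ be a small constant.

For $N\ge1$, call a closed ball $B=\overline B_r(z)$ with $r\le r_0$ **$N$-admissible** if the cylinder $B_{Rr}(z)\times[0,r^2/N]$ lies in the domain of $u$ and
$$0<\sup_{B_{Rr}(z)\times[0,r^2/N]}|u|\le e^N\sup_B|g| .$$

Given such a ball and $y\in B$, change variables by
$$x=y+\varrho A(y,0)^{1/2}x',\qquad t=\varrho^2t',\qquad\varrho=2\sqrt\Lambda\,r.$$
The new Lipschitz and Hölder constants are $O(r^{2/3})$, and so are the lower order coefficients. For small $r_0$, Proposition 7 applies with $4\Lambda N$ in place of $N$. It gives
$$|u(x,t)|\le CN^n\exp\Big(CN\frac{|x-y|^2+Nt}{\rho^2}\Big)\sup_{B_\rho(y)}|g|\tag{21}$$
for $x,y\in B$, $0\le t\le cr^2/N$ and $0<\rho\le r$.

Say that a closed cube has **index at most $N$** if it lies in an $N$-admissible ball. This property passes to subcubes. By (21), $g$ does not vanish identically on such a cube.

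**Lemma 8.** *There are an integer $K\ge2$ and constants $N_1\ge2$ and $C$ with the following property. Divide a cube $Q$ of index at most $N$ into $K^n$ equal subcubes $q$. Then:*

*(a) Every $q$ satisfies $\sup_Q|g|\le e^{CN}\sup_q|g|$.*

*(b) If $N\ge N_1$, some $q$ has index at most $N/2$.*

*(c) If $N<N_1$, some $q$ satisfies $\sup_q|g|\le4\inf_q|g|$.*

*Proof.* For any fixed $K$, (a) follows from (21) with $t=0$.

Let $Q$ have center $y_0$ and side $l$. By (21), $\sup_Q|g|\le e^{C_1N}\sup_{B_{l/8}(y_0)}|g|$. Let $y_1$ maximize $|g(y)|e^{-8C_1N|y-y_0|/l}$ over $Q$. The maximum is at least $e^{-2C_1N}\sup_Q|g|$, so $|y_1-y_0|\le l/4$. By maximality,
$$|g(y)|\le e^{8C_1N|y-y_1|/l}\,|g(y_1)|\qquad\text{on }B_{l/4}(y_1).\tag{22}$$

Let $\tau$ be small and $r'=\tau^2l$. For $x\in B_{Rr'}(y_1)$ and $t\le2r'^2/N$, apply (21) with $y=x$ and $\rho=\tau l$, and then apply (22). This gives
$$|u(x,t)|\le CN^ne^{C\tau N}|g(y_1)|\le CN^ne^{N/4}|g(y_1)|,\tag{23}$$
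once $\tau$ is fixed small enough.

Choose $N_1\ge 2$ so that $CN^n\le e^{N/4}$ for $N\ge N_1$. For such $N$, (23) says that $\overline B_{r'}(y_1)$ is $N/2$-admissible.

For $N<N_1$, (23) and the gradient bound give $\frac12|g(y_1)|\le|g|\le2|g(y_1)|$ on $B_{cr'}(y_1)$, for some $c\in(0,1)$.

For a large fixed $K$, the ball $B_{cr'}(y_1)$ contains one of the subcubes. This proves (b) and (c). ∎

**Lemma 9.** *If $Q$ has index at most $N$ and $E\subset Q$ has positive measure, then*
$$\sup_Q|g|\le(2|Q|/|E|)^{CN}\sup_E|g|.$$

*Proof.* Subdivide repeatedly as in Lemma 8, and label the cubes as follows.

- The cube $Q$ has label $N$.
- If a cube has label $N'>0$, all its children but one keep this label. The exception is the child given by (b) or (c). It gets label $N'/2$ in case (b) and label $0$ in case (c).
- Children of a cube with label $0$ have label $0$.

Every nonzero label is at least $1$ and bounds the index of its cube.

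Let $N_k(x)$ be the label of the cube of generation $k$ that contains $x$. Then
$$\int_QN_{k+1}\le(1-\tfrac12K^{-n})\int_QN_k.$$
By (a), (c) and the continuity of $g$, for almost every $x\in Q$,
$$0\le\log\frac{\sup_Q|g|}{|g(x)|}\le C\sum_{k\ge0}N_k(x).$$
Hence the mean of $\log(\sup_Q|g|/|g|)$ over $Q$ is at most $CN$.

The same holds with any subcube in place of $Q$, so $\|\log|g|\|_{\mathrm{BMO}(Q)}\le CN$. The John–Nirenberg inequality [20] now gives
$$|\{x\in Q:|g(x)|\le e^{-s}\sup_Q|g|\}|\le Ce^{-cs/N}|Q|\qquad(s\ge0).$$
Take $e^{-s}=\sup_E|g|/\sup_Q|g|$. ∎

**Lemma 10.** *Let $\mathcal K$ be a compact subset of a connected open set $\Omega$. Let $u$ solve (13) in $\Omega\times[0,T]$, with $|u|\le M$. Suppose $N\ge\max(1,1/T)$ and $\sup_{\mathcal K}|g|\ge e^{-N}M>0$. Then there are $r_1,C>0$, depending only on $\Omega,\mathcal K,\Lambda$, such that every ball $\overline B_{r_1}(y)$ with $y\in\mathcal K$ is $CN$-admissible. Moreover,*
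$$M\le(C/|E|)^{CN}\sup_E|g|\qquad\text{for all measurable }E\subset\mathcal K\text{ with }|E|>0.\tag{24}$$

*Proof.* Enlarge $\mathcal K$ to a connected compact subset of $\Omega$. Choose $r_1\le r_0$ with $Rr_1<\operatorname{dist}(\mathcal K,\partial\Omega)$.

Suppose $z\in\mathcal K$ and $\sup_{B_{r_1}(z)}|g|\ge e^{-N'}M$ for some $N'\ge N$. Then $\overline B_{r_1}(z)$ is $N'$-admissible. By (21), $\sup_{B_{r_1}(y)}|g|\ge e^{-CN'}M$ whenever $|y-z|\le r_1$. A chain of bounded length gives $\sup_{B_{r_1}(y)}|g|\ge e^{-CN}M$ for all $y\in\mathcal K$. This proves the first claim.

Cover $\mathcal K$ by boundedly many cubes of diameter $r_1$ centered in $\mathcal K$. Each has index at most $CN$, and by (21) each satisfies $\sup_Q|g|\ge e^{-CN}M$. One of them has $|E\cap Q|\ge c|E|$. Lemma 9 on that cube gives (24). ∎

*Proof of Theorem 2.* Apply Lemma 10 with $\Omega=B_2$ and $\mathcal K=\overline B_1$. If $B$ has radius at most $r_1/\sqrt n$, its circumscribed cube has index at most $CN$, and Lemma 9 gives the result. For larger balls $|B|\approx1$, and the result follows from (24). ∎

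## 5. Proof of Theorem 3

**Step 1: an estimate at one time.** Fix $\eta>0$. We claim that there are $C$ and $\theta\in(0,1)$ such that Dirichlet solutions of (1) satisfy
$$\|u(t_2)\|_2\le e^{C/(t_2-t_1)}\,\|u(t_1)\|_2^{1-\theta}\,\|u(t_2)\|_{L^1(E)}^\theta\tag{25}$$
whenever $0<t_2-t_1\le1$ and $E\subset\Omega$ has $|E|\ge\eta$.

Reverse time at $t_2$, and put $T'=(t_2-t_1)/2$. We may assume that $g=u(t_2)\not\equiv0$. The supremum $M$ of the reversed solution on $\Omega\times[0,T']$ satisfies
$$M\le CT'^{-n/4}\|u(t_1)\|_2.$$
Let $x_*$ maximize $|g|$, and put $N=1/T'+\log(M/|g(x_*)|)$.

Let $\bar x\in\partial\Omega$ be nearest to $x_*$. Use the coordinates
$$x=\bar x+\varrho A(\bar x,0)^{1/2}O\,(x'+\tfrac12e_n),\qquad t=\varrho^2t',$$
where the orthogonal matrix $O$ makes $e_n$ the inner normal at $x'=-\frac12e_n$.

Fix $\varrho$ small in terms of $\Omega$ and $\Lambda$. If $|x_*-\bar x|\le c\varrho$, then $x_*$ corresponds to a point of $B_1$, and Proposition 7 applies. With $r=\frac14$, it gives a point at distance at least $c\varrho$ from $\partial\Omega$ where $|g|\ge e^{-CN}M$. If $|x_*-\bar x|>c\varrho$, then $x_*$ itself is such a point.

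Thus $\sup_{\mathcal K}|g|\ge e^{-CN}M$ for a fixed compact set $\mathcal K\subset\Omega$. Enlarge $\mathcal K$ so that $|\Omega\setminus\mathcal K|\le\eta/4$. By Chebyshev's inequality, $|g|\le2\|g\|_{L^1(E)}/\eta$ on a subset of $E\cap\mathcal K$ of measure at least $\eta/4$. Now (24) gives $M\le e^{C_2N}\|g\|_{L^1(E)}$ for some $C_2\ge2$. With $\theta=1/C_2$, this reads
$$|g(x_*)|\le e^{1/T'}M^{1-\theta}\|g\|_{L^1(E)}^\theta ,$$
and (25) follows.

**Step 2: iteration in time.** Let $\mathcal D_t$ be the slice of $\mathcal D$ at time $t$, and let $\mathcal I=\iint_{\mathcal D}|u|$. Choose $\eta>0$ so that $\mathcal T=\{t:|\mathcal D_t|\ge\eta\}$ has positive measure. Let $t_*\in(0,T)$ be a density point of $\mathcal T$. Put
$$q=1-\theta/2,\qquad t_k=t_*+q^kl,\qquad d_k=t_k-t_{k+1}.$$
For small $l>0$, we have $|(t_{k+1},t_k)\setminus\mathcal T|\le d_k/4$ for all $k\ge0$. So the later half of $(t_{k+1},t_k)$ contains a time $t\in\mathcal T$ with $\|u(t)\|_{L^1(\mathcal D_t)}\le4\mathcal I/d_k$. The energy inequality and (25) give
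$$\|u(t_k)\|_2\le C\|u(t)\|_2\le e^{C_3/d_k}\,\|u(t_{k+1})\|_2^{1-\theta}\,\mathcal I^\theta .$$

Choose $C_4$ with $C_4\big(1-(1-\theta)/q\big)\ge C_3$. The bounded sequence $Z_k=e^{-C_4/d_k}\|u(t_k)\|_2$ then satisfies $Z_k\le Z_{k+1}^{1-\theta}\mathcal I^\theta$. Taking the supremum over $k$ gives $\sup_kZ_k\le\mathcal I$. Hence
$$\|u(T)\|_2\le C\|u(t_0)\|_2\le Ce^{C_4/d_0}\,\mathcal I.\qquad∎$$
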